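\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Ker}{\operatorname{Ker}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Waves in a random medium: The dynamically stable class\\ for the kinetic limit}
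\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation with a weak Gaussian random potential in the kinetic regime, in dimension $d\geq3$, for initial data which may depend on the medium. Among the data with tight chaos order we single out the \emph{outgoing} ones, by a condition which involves only the free flow. The dynamics preserves this class for all macroscopic times, and the linear Boltzmann equation holds on it in probability. It is the largest class with these properties which is stable under localization in phase space and in the chaos order. For all other tight data we determine the limit dynamics and show that it approaches a Boltzmann evolution at large times. This answers a question of Breteaux and Nier. The only assumption on the potential is the scale invariant one, $V\in L^{2d/(d+2)}$. The proof rests on endpoint Strichartz estimates and one commutation relation, and uses no diagram expansion.
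\end{abstract}

\section{Introduction}

A wave which travels for a long time in a weakly disordered medium is expected to obey a radiative transfer equation \cite{RPK}. The basic model is
\[
i\partial_t\psi=-\Delta\psi+\sqrt h\,\cV\psi ,
\]
where $\cV$ is a stationary Gaussian field, observed at times and distances of order $1/h$. Spohn \cite{Spo} derived the linear Boltzmann equation for short macroscopic times. Erd\H os and Yau \cite{EY} derived it for all macroscopic times when the covariance is smooth and radial. Diffusive times were reached in \cite{ESY}, \cite{Her} and, by resolvent methods on the lattice, in \cite{BDH}. Chen \cite{Che} and Butz \cite{But} proved self-averaging of the Wigner function on the lattice.

In these works the initial datum is independent of the medium. Breteaux and Nier \cite{BN} pointed out that this fits badly with the semigroup property of the limit equation. At a positive macroscopic time the solution is strongly correlated with the medium, so the theorems cannot be restarted from it, although it goes on obeying the Boltzmann equation. The approximate semigroup property of \cite{Her} compares averaged evolutions with and without a resampling of the potential, and does not say which medium-dependent data are admissible. The question raised in \cite{BN} is to find a \emph{dynamically stable} class of data for which the kinetic equation holds. Following \cite{Bre}, they work in the Fock space. They prove that exponential bounds on the number operator, that is on the chaos order, propagate for a short macroscopic time under a scale invariant assumption on the potential. They leave open both the class and the evolution of the Wigner measures.

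We solve these two problems under the same assumption on the potential, for all macroscopic times. We consider all data with tight chaos order, which include those of \cite{BN}. Such a datum is called outgoing if, roughly speaking, it carries no information on the part of the medium which it is about to cross.
\begin{itemize}
\item The outgoing class is preserved by the dynamics. On it the Boltzmann equation holds in probability, and the limit is Markovian (Theorem~\ref{th:stable}, Corollary~\ref{co:markov}).
\item Every dynamically stable class on which the Boltzmann equation holds, and which is stable under localization in phase space and in the chaos order, consists of outgoing data (Theorem~\ref{th:max}).
\item For every tight datum the wave function has a limit dynamics, given by a closed equation (Theorem~\ref{th:limit}). Its Wigner measures need not solve the Boltzmann equation, but they do so asymptotically at large times (Theorem~\ref{th:attract}).
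\end{itemize}
The assumption on the potential allows an unbounded power spectrum and a field $\cV$ which is only a distribution. To our knowledge the kinetic limit was not known in this generality even for deterministic data.

The main observation is the following. Let $A_h(I)$ be the annihilation part of the potential, integrated along the free flow over a macroscopic time interval $I$. On each chaos, $A_h(I)A_h(J)^*$ converges \emph{in operator norm} to $|I\cap J|$ times the collision rate. Norm convergence applies to data which depend on $h$ and on the medium in an arbitrary way. It leads to a limit space in which every vector splits into an outgoing and an incoming part.

Several ideas come from elsewhere. The combination of Young's inequality with endpoint Strichartz estimates is that of \cite{BN}. The smallness of crossing terms is the mechanism of \cite{Spo,EY}. Accardi, Lu and Volovich \cite{ALV} (see also \cite{Gou}) found, at the level of correlation functions, that such scalings turn a Bose field into a free noise. Our limit equation is an operator valued relative of the stochastic equations of K\"ummerer and Speicher \cite{KS}, and the algebra behind it is of Toeplitz--Pimsner type \cite{Pim}. Limits of the full unitary dynamics for a finite system coupled to a reservoir are studied in \cite{DD}. The word ``outgoing'' is borrowed from Lax and Phillips \cite{LP}, and the classical analogue of our condition is the one-sided chaos of Lanford's theorem \cite{BGSS}.

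The analysis has the following limitations.
\begin{itemize}
\item It concerns fixed macroscopic times and gives no rate of convergence.
\item The field is Gaussian and $d\geq3$.
\item We say nothing about data whose chaos order tends to infinity with $1/h$.
\end{itemize}

\noindent\textbf{Outline of the article.}
\begin{description}
\item[a)] Section~\ref{sec:setting} sets up the problem and states the results.
\item[b)] Section~\ref{sec:stri} derives an a priori bound from Strichartz estimates.
\item[c)] Section~\ref{sec:comm} proves the commutation relation.
\item[d)] Section~\ref{sec:limit} constructs the limit dynamics.
\item[e)] Section~\ref{sec:out} treats outgoing data.
\item[f)] Section~\ref{sec:all} proves maximality and the large time result.
\end{description}

Throughout, $d\geq3$, $r=\frac{2d}{d-2}$ and $r'=\frac{2d}{d+2}$. The parameter $h$ runs through a fixed sequence tending to $0$. Scalar products are antilinear on the left.

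\section{Random fields, Fock space and main results}\label{sec:setting}

\subsection{The Fock space presentation}

Let $(W_y)_{y\in\R^d}$ be a white noise on a probability space $\Omega$, and let
\[
\cV(x)=\int V(y-x)W_y\,dy,\qquad V\in L^{r'}(\R^d;\R).
\]
The chaos decomposition \cite{Jan} gives
\[
\cH=L^2(\R^d\times\Omega)=\bigoplus_{n\geq0}\cH_n,\qquad \cH_n\simeq L^2\big(\R^d_x;L^2_{\rm sym}(\R^{dn})\big).
\]
We write $\Pi_n$ for the projection on $\cH_n$ and $N=\sum n\Pi_n$. Multiplication by $\cV$ is $a+a^*$, where
\[
(a\varphi)(x,Y)=\sqrt n\int V(y-x)\varphi(x,y,Y)\,dy,\qquad \varphi\in\cH_n .
\]
Equivalently $a\varphi=\int V(y-x)\mathsf D_y\varphi\,dy$, with $\mathsf D$ the Malliavin derivative. Mixed states are handled by adding a spectator variable, as in \cite{BN}.

If $V\in L^2$, then $H_h=-\Delta+\sqrt h(a+a^*)$ is essentially self-adjoint on finite sums of vectors of $\cH_n\cap D(\Delta)$. Indeed $H_h^*\psi=\pm i\psi$ implies
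$\|\Pi_{\leq n}\psi\|^2\leq C\sqrt{n+1}\,\|\Pi_n\psi\|\|\Pi_{n+1}\psi\|$, which forces $\psi=0$. We use macroscopic time and set
\[
U_h(t)=e^{-itH_h/h},\qquad U^0_h(t)=e^{it\Delta/h}.
\]
For $V\notin L^2$ we use the definition of \cite[Subsection~7.4]{BN}: if $V_k\in H^2\cap L^{r'}$ tends to $V$ in $L^{r'}$, then for fixed $h$ the corresponding groups converge strongly, locally uniformly in $t$, to a unitary group $U_h(t)$ which depends only on $V$. Nothing else is assumed from \cite{BN}. By Trotter's formula $U_h(t)$ commutes with $L^\infty(\Omega)$, so it acts unitarily on $L^2(\R^d)$ for each realization of the medium. Finally we put
\[
a_h(t)=h^{-1/2}U_h^0(-t)\,a\,U_h^0(t),\qquad A_h(I)=\int_Ia_h(t)\,dt .
\]
For a bounded interval $I$, the operator $A_h(I)$ is bounded on each $\cH_n$ uniformly in $h$ (Lemma~\ref{le:stri}).

\subsection{Observables and the Boltzmann semigroup}

Let $X=\R^d_x\times\R^d_p$ and $\Phi_t(x,p)=(x+2tp,p)$. For $b$ in the algebra $BUC(X)$ of bounded uniformly continuous functions, $b^h$ denotes the anti-Wick quantization of $b(hx,D_x)$, so that $\|b^h\|\leq\|b\|_\infty$. For smooth symbols with bounded derivatives it differs from the Weyl and standard quantizations by $O(h)$ \cite{Zwo}. By density, the following limits hold in norm, the second one locally uniformly in $t$:
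\begin{equation}\label{eq:calc}
b^hc^h-(bc)^h\to0,\qquad U^0_h(-t)\,b^h\,U^0_h(t)-(b\circ\Phi_t)^h\to0 .
\end{equation}

Let $\rho=(2\pi)^{-d/2}\widehat V$ and $R=|\rho|^2$. The collision kernel and the collision rate are
\[
\sigma(p,dq)=2\pi R(p-q)\,\delta(|p|^2-|q|^2)\,dq,\qquad \sigma(p)=\sigma(p,\R^d).
\]
The Stein--Tomas inequality $\|\widehat f\|_{L^2(S^{d-1})}\leq C\|f\|_{L^{r'}}$ \cite{Ste} and scaling give $\sup_p\sigma(p)\leq C\|V\|^2_{L^{r'}}$. Hence $\sigma(p,\cdot)$ depends continuously on $V$ in total variation, uniformly in $p$. Set
\[
(\eta_tb)(x,p)=\int b\big(x+2t(p-q),q\big)\,\sigma(p,dq),\qquad Q=\eta_0-\sigma .
\]
Let $\cD$ be the set of real $V$ with $\widehat V\in C_c^\infty(\R^d\setminus\{0\})$. It is dense in $L^{r'}(\R^d;\R)$. The following facts are elementary for $V\in\cD$ and extend by density: $\sigma\in C_0(\R^d)$; the map $t\mapsto\eta_tb$ is continuous with values in $C_0(X)$ when $b\in C_0(X)$; and
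\begin{equation}\label{eq:diffuse}
\lim_{\varepsilon\to0}\ \sup\{\sigma(p,S):\ p\in\R^d,\ \operatorname{diam}S\leq\varepsilon\}=0 .
\end{equation}
Let $B_t$ be the contraction semigroup on $C_0(X)$ generated by $2p\cdot\nabla_x+Q$. For a finite measure $\mu_0$, the measure $\mu_t=B_t^*\mu_0$ is the solution of the linear Boltzmann equation with datum $\mu_0$.

\subsection{Outgoing data and the results}

\begin{definition}
A \emph{family} is a bounded sequence $(\psi_h)$ in $\cH$. It is \emph{tight} if
\[
\lim_{M\to\infty}\limsup_{h\to0}\|\Pi_{>M}\psi_h\|=0 .
\]
It is \emph{outgoing} if it is tight and
\begin{equation}\label{eq:out}
\lim_{h\to0}\big\|A_h([0,t])\,b^h\,\Pi_n\psi_h\big\|=0\qquad\text{for all } t>0,\ n\geq0,\ b\in C_0(X).
\end{equation}
\end{definition}

Outgoing families form a vector space which contains all deterministic families. We write $\psi_h(t)=U_h(t)\psi_h$ and introduce the random variable
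\[
Y_h(t,b)=\langle\psi_h(t),b^h\psi_h(t)\rangle_{L^2(\R^d)}-\langle\psi_h,(B_tb)^h\psi_h\rangle_{L^2(\R^d)} .
\]
We say that $(\psi_h)$ \emph{obeys the averaged Boltzmann law} if $\E Y_h(t,b)\to0$ for all $t\geq0$ and $b\in C_0(X)$.

\begin{theorem}\label{th:stable}
Let $d\geq3$ and $V\in L^{2d/(d+2)}(\R^d;\R)$, and let $(\psi_h)$ be outgoing.
\begin{description}
\item[a)] For all $t\geq0$, $b\in C_0(X)$ and $n\geq0$, the families $(U_h(t)\psi_h)$, $(b^h\psi_h)$ and $(\Pi_n\psi_h)$ are outgoing.
\item[b)] For all $T>0$ and $b\in C_0(X)$,
\[
\lim_{h\to0}\ \sup_{0\leq t\leq T}\E\,|Y_h(t,b)|=0 .
\]
\end{description}
\end{theorem}

In b) the initial Wigner function may be random. It is transported by the Boltzmann equation realization by realization. Since a) allows us to restart after a measurement, \eqref{eq:calc} and an induction on $k$ give the Markov property.

\begin{corollary}\label{co:markov}
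If $(\psi_h)$ is outgoing, $t_j\geq0$ and $b_j\in C_0(X)$, then in $L^1(\Omega)$
\[
\big\|b_k^hU_h(t_k)\cdots b_1^hU_h(t_1)\psi_h\big\|^2_{L^2(\R^d)}
-\big\langle\psi_h,\big(B_{t_1}|b_1|^2B_{t_2}|b_2|^2\cdots B_{t_k}|b_k|^2\big)^h\psi_h\big\rangle_{L^2(\R^d)}\to0 .
\]
\end{corollary}

The next two theorems hold under the same assumptions on $d$ and $V$.

\begin{theorem}\label{th:max}
Let $\mathcal C$ be a set of tight families which is stable under $U_h(t)$ for $t\geq0$, under $b^h$ for $b\in C_c(X)$, and under every $\Pi_n$. If all its elements obey the averaged Boltzmann law, then all its elements are outgoing.
\end{theorem}

\begin{theorem}\label{th:attract}
Let $(\psi_h)$ be tight. Then $(\psi_h(t))$ is tight for every $t\in\R$. Along a subsequence, the Wigner measures
$\mu_t(b)=\lim\langle\psi_h(t),b^h\psi_h(t)\rangle_{\cH}$ exist for all $t\geq0$. Along any such subsequence,
\[
\lim_{t\to\infty}\ \sup_{s\geq0}\ \|\mu_{t+s}-B_s^*\mu_t\|_{TV}=0 .
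\]
\end{theorem}

\begin{remark}
Tightness alone does not give the Boltzmann equation. Let $(\varphi_h)$ be deterministic and normalized, with Wigner measure $\delta_{(0,p_0)}$ and $\sigma(p_0)>0$. For $T>0$ the family $\psi_h=U_h(-T)\varphi_h$ is tight and has $\mu_T=\delta_{(0,p_0)}$. This is not of the form $B_T^*\mu_0$: the paths without collision would force the initial momentum to be $p_0$, and the paths with one collision would then change it, by \eqref{eq:diffuse}.
\end{remark}

Condition \eqref{eq:out} can be checked geometrically. Write the elements of $\cH_n$, $n\geq1$, as $\varphi(x,y,Y)$ with $y\in\R^d$. For $\chi\in C_c^\infty(\R^{2d})$ let $\chi^{\rm rel}=\chi^{\rm Weyl}(h(x-y),D_x)$. The limit points of $\chi\mapsto\langle\Pi_n\psi_h,\chi^{\rm rel}\Pi_n\psi_h\rangle$ are positive measures, which we call the \emph{relative Wigner measures} of $(\psi_h)$.

\begin{proposition}\label{pr:geom}
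A tight family is outgoing if all its relative Wigner measures vanish on the precollisional set $\{(-2tp,p):\ t>0,\ p\neq0\}$.
\end{proposition}

For instance, a tight family is outgoing if $\psi_h(x)$ depends only on the white noise within distance $o(1/h)$ of $x$.

\section{Strichartz estimates and an a priori bound}\label{sec:stri}

We use the estimates of Keel and Tao \cite{KT}. For $q\geq2$ and $\frac2q+\frac ds=\frac d2$,
\begin{equation}\label{eq:KT}
\|e^{it\Delta}f\|_{L^q_tL^s_x}\leq C\|f\|_{L^2},\qquad
\Big\|\int_0^te^{i(t-\tau)\Delta}F(\tau)\,d\tau\Big\|_{L^2_tL^r_x}\leq C\|F\|_{L^2_tL^{r'}_x}.
\end{equation}
Set $(S_hf)(t)=\int_0^ta_h(t)a_h^*(s)f(s)\,ds$.

\begin{lemma}\label{le:stri}
Let $\kappa=C_d\|V\|_{L^{r'}}$, with $C_d$ large enough. For $\varphi\in\cH_n$ and $f\in L^2(\R_+;\cH_{n-1})$,
\begin{gather*}
\|a_h(\cdot)\varphi\|_{L^2(\R;\cH)}\leq\kappa\sqrt n\,\|\varphi\|,\qquad
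\Big\|\int a_h^*(s)f(s)\,ds\Big\|\leq\kappa\sqrt n\,\|f\|_{L^2},\\
\|S_hf\|_{L^2(\R_+;\cH)}\leq\kappa^2n\,\|f\|_{L^2}.
\end{gather*}
If $a$ and $a^*$ in $S_h$ are built with different potentials, the last bound holds with the product of the two constants.
\end{lemma}

\begin{proof}
By scaling in time we may take $h=1$. Young's inequality gives
\[
\|V(y-x)g(x)\|_{L^2_yL^{r'}_x}=\big\||V(-\cdot)|^{r'}*|g|^{r'}\big\|_{L^{2/r'}}^{1/r'}\leq\|V\|_{L^{r'}}\|g\|_{L^2}.
\]
Symmetrization in $(y,Y)$ is an average of isometries of $L^2_{y,Y}L^{r'}_x$. So $a^*:\cH_{n-1}\to L^2_{y,Y}L^{r'}_x$ has norm at most $\sqrt n\|V\|_{L^{r'}}$, and by duality so has $a:L^2_{y,Y}L^r_x\to\cH_{n-1}$. Apply \eqref{eq:KT} with $q=2$ in the variable $x$ for fixed $(y,Y)$, and exchange the $L^2$ norms in $t$ and $(y,Y)$. This gives the first and third bounds. The second is dual to the first.
\end{proof}

Let $V\in L^2\cap L^{r'}$ and $\psi\in\cH$. Put
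\[
u(t)=U_h^0(-t)U_h(t)\psi,\qquad u_n=\Pi_nu,\qquad j_n(t)=a_h(t)u_{n+1}(t).
\]
Testing the equation against $\cH_n\cap D(\Delta)$ gives, with $u_{-1}=0$,
\begin{equation}\label{eq:duh}
u_n(t)=\Pi_n\psi-i\int_0^ta_h^*(s)u_{n-1}(s)\,ds-i\int_0^tj_n(s)\,ds .
\end{equation}
The next bound requires no number estimate on $\psi$.

\begin{lemma}\label{le:apriori}
There is a constant $C$, depending only on $T$ and on an upper bound for $\kappa$, such that for all $h$ and $n$, and all $s,t\in[0,T]$,
\[
\|j_n\|_{L^2(0,T;\cH)}\leq C2^n\|\psi\|,\qquad\|u_n(t)-u_n(s)\|\leq C2^n|t-s|^{1/2}\|\psi\| .
\]
\end{lemma}

\begin{proof}
The second bound follows from the first, \eqref{eq:duh} and Lemma~\ref{le:stri}. For the first, unitarity and time translation allow us to assume $\|\psi\|=1$ and $\kappa^2T\leq1/8$. Applying $a_h(t)$ to \eqref{eq:duh} at level $n+1$, we get
\begin{equation}\label{eq:j}
j_n(t)=f_n(t)-i\int_0^ta_h(t)j_{n+1}(s)\,ds,\qquad f_n=a_h(\cdot)\Pi_{n+1}\psi-iS_hu_n ,
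\end{equation}
and $\|f_n\|_{L^2(0,T)}\leq2\kappa(n+1)$. Let $z_{n,m}=\int_0^T(T-t)^{m/2}\|j_n(t)\|\,dt$. By Cauchy--Schwarz and Lemma~\ref{le:stri}, for $\varphi\in\cH_{n+1}$,
\[
\int_s^T(T-t)^{m/2}\|a_h(t)\varphi\|\,dt\leq\kappa\sqrt{\frac{n+1}{m+1}}\,(T-s)^{(m+1)/2}\|\varphi\| .
\]
Therefore
\[
z_{n,m}\leq2\kappa(n+1)T^{(m+1)/2}+\kappa\sqrt{\frac{n+1}{m+1}}\;z_{n+1,m+1}.
\]
Iterate from $m=0$. After $m$ steps the coefficient of $z_{n+m,m}$ is $\kappa^m\binom{n+m}m^{1/2}\leq\kappa^m2^{(n+m)/2}$. The trivial bound $z_{n+m,m}\leq T^{1+m/2}h^{-1/2}\|V\|_{L^2}\sqrt{n+m+1}$ shows that the remainder tends to $0$ as $m\to\infty$, for fixed $h$. Hence
\[
z_{n,0}\leq2^{n/2}\sum_{m\geq0}2^{-m}(n+m+1)\leq C(n+1)2^{n/2}.
\]
Finally \eqref{eq:j} gives $\|j_n\|_{L^2}\leq2\kappa(n+1)+\kappa\sqrt{n+1}\,z_{n+1,0}\leq C2^n$.
\end{proof}

\section{The commutation relation in the kinetic regime}\label{sec:comm}

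\begin{proposition}\label{pr:comm}
There is $\Theta\in C_0(\R^d_p)$ with $2\Re\Theta=\sigma$ for which the following holds. Let $I,J$ be bounded intervals and $b\in C_0(X)\oplus\mathbb C1$. Then, in operator norm on each $\cH_n$,
\begin{gather}
A_h(I)\,b^h\,A_h(J)^*-\Big(\int_{I\cap J}\eta_tb\,dt\Big)^h\to0,\label{eq:comm1}\\
\iint_{s<t,\ s,t\in I}a_h(t)a_h^*(s)\,ds\,dt-|I|\,\Theta^h\to0.\label{eq:comm2}
\end{gather}
The same is true if $a_h$ is built with potentials $V_h\to V$ in $L^{r'}$.
\end{proposition}

\begin{proof}
Assume first $V\in\cD$. By density we may take $b=\int e^{i(\xi\cdot x+\zeta\cdot p)}d\nu(\xi,\zeta)$, where $\nu$ has a Schwartz density or is $\delta_0$. We may also replace $b^h$ by the standard quantization $\Op(b)=\int e^{ih\xi\cdot x}e^{i\zeta\cdot D_x}d\nu$. Both operators to be studied have the form
\[
T=\iint\theta(t,s)\,a_h(t)\Op(b)\,a_h^*(s)\,ds\,dt,
\]
where $\theta$ is the indicator function of a rectangle or a triangle. In Fourier variables for the field,
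\[
a_h(t)=\int\overline{\rho(k)}\,e_k(t)\,a_k\,dk,\qquad e_k(t)=h^{-1/2}U_h^0(-t)e^{ik\cdot x}U_h^0(t).
\]
The relation $a_ka^*_{k'}=\delta(k-k')+a^*_{k'}a_k$ splits $T$ into a contraction $T_1$ and a crossing term $T_2$.

\medskip\noindent\textbf{The contraction.} A computation on plane waves, with $s=t-h\tau$, gives
\begin{gather*}
T_1=\iint\theta(t,t-h\tau)\Op(F_{t,\tau})\,d\tau\,dt,\\
F_{t,\tau}(x,p)=\int R(k)\,e^{i\tau(2p\cdot k-|k|^2)}\,b(x+2tk,p-k)\,dk .
\end{gather*}
When $b=e^{i(\xi\cdot x+\zeta\cdot p)}$, the symbol $F_{t,\tau}$ is $b$ times a function of $p$. By the dispersive estimate this function is $O(\langle\tau\rangle^{-d/2})$, uniformly in $t,\xi,\zeta,p$. So in general $\|F_{t,\tau}\|_\infty$ and $\|\Op(F_{t,\tau})\|$ are $O(\langle\tau\rangle^{-d/2})$, which is integrable. For fixed $(t,\tau)$ we have $\Op(F_{t,\tau})-F_{t,\tau}^h\to0$. Moreover $\int_\R F_{t,\tau}\,d\tau=\eta_tb$. Dominated convergence now shows that $T_1$ has the limits stated in \eqref{eq:comm1} and \eqref{eq:comm2}, with
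\[
\Theta(p)=\int_0^\infty\!\!\int R(k)e^{i\tau(2p\cdot k-|k|^2)}\,dk\,d\tau .
\]
The Riemann--Lebesgue lemma gives $\Theta\in C_0$, and $2\Re\Theta=\eta_01=\sigma$.

\medskip\noindent\textbf{The crossing term.} On $\cH_n$, $T_2$ is the sum of $n$ copies of an operator which acts on the particle and one field variable. It suffices to show that this operator is $o(1)$ for $b=e^{i(\xi\cdot x+\zeta\cdot p)}$, uniformly in $(\xi,\zeta)$. It maps the fiber of total momentum $p+k=m$ to the fiber $m+h\xi$. Between these fibers its kernel $K(k',k)$ satisfies
\[
|K(k',k)|=h^{-1}|\rho(k)\rho(k')|\,\big|\widehat\theta(\alpha/h,\beta/h)\big| ,
\]
where $\widehat\theta(\alpha,\beta)=\iint\theta(t,s)e^{i(t\alpha+s\beta)}ds\,dt$ and
\[
w=m-k-k',\qquad\alpha=|w+h\xi+k|^2-|w+h\xi|^2,\qquad\beta=|w|^2-|w+k'|^2 .
\]
On the support of $K$ we have $c\leq|k|,|k'|\leq C$. If $k$ is fixed, $w$ ranges over a ball of radius $C$, $\alpha$ is affine in $w$ with gradient $2k$, and $\beta-|w|^2$ is constant. If $k'$ is fixed, $\beta$ is affine in $w$ with gradient $-2k'$, and $\alpha+|w+h\xi|^2$ is constant.

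In both cases the image of Lebesgue measure on the ball under $w\mapsto(\alpha,\beta)$ has a uniformly bounded density. Indeed the affine function determines one coordinate of $w$, with Jacobian at least $2c$. The remaining coordinates $w_\perp$ lie in a ball of radius $C$ in $\R^{d-1}$. After a translation, the second function is $\pm|w_\perp|^2$ plus a constant. The density of $|w_\perp|^2$ at $\varrho^2$ is $O(\min(\varrho,C)^{d-2}/\varrho)$, which is bounded because $d\geq3$.

Now split $\widehat\theta\in L^2(\R^2)$ as $\theta_1+\theta_2$ with $\theta_1\in L^1$ and $\|\theta_2\|_{L^2}\leq\varepsilon$. Using Cauchy--Schwarz for $\theta_2$, we find
\[
\sup_k\int|K|\,dk'+\sup_{k'}\int|K|\,dk\leq Ch^{-1}\big(h^2\|\theta_1\|_{L^1}+h\varepsilon\big).
\]
Schur's test gives $\|T_2\|\to0$.

\medskip\noindent\textbf{General $V$.} By Lemma~\ref{le:stri}, the operator $T$ on $\cH_n$ is a locally Lipschitz function of $V\in L^{r'}$, uniformly in $h$. With $n=0$, \eqref{eq:comm2} then shows that $V\mapsto\Theta$ is Lipschitz on bounded subsets of $\cD$, from $L^{r'}$ to $L^\infty$. This defines $\Theta$ for all $V$. Since $\eta_t$ is also continuous in $V$, all the assertions follow by density.
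\end{proof}

\section{The limit dynamics}\label{sec:limit}

\subsection{The asymptotic space}

Fix a free ultrafilter $\fU$ on the set of values of $h$. A bounded numerical sequence tends to $0$ if and only if it does so along every such $\fU$. Let $\cK_n$ be the ultrapower of $\cH_n$. This is the Hilbert space of bounded sequences in $\cH_n$, with scalar product $\lim_\fU\langle\varphi_h,\varphi_h'\rangle$, modulo null sequences. Let $\cK=\bigoplus_n\cK_n$.

A family has a class $[\psi_h]=([\Pi_n\psi_h])_n\in\cK$, and $\|[\psi_h]\|\leq\lim_\fU\|\psi_h\|$. It is tight if and only if equality holds for every $\fU$. Each $\psi\in\cK$ is the class of a tight family: choose representatives of its components whose norms do not depend on $h$.

By \eqref{eq:calc}, $b\mapsto[b^h]$ is a $*$-representation of $BUC(X)$ on $\cK$. We write simply $b$ for $[b^h]$. For a tight family with class $\psi$ we have $\lim_\fU\langle\psi_h,b^h\psi_h\rangle=\langle\psi,b\psi\rangle$.

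Let $\ell(I)=[A_h(I)]$, which maps $\cK_{n+1}$ to $\cK_n$ and vanishes on $\cK_0$. Proposition~\ref{pr:comm} gives the exact relation
\begin{equation}\label{eq:rel}
\ell(I)\,b\,\ell(J)^*=\int_{I\cap J}\eta_tb\,dt,\qquad b\in C_0(X)\oplus\mathbb C1 .
\end{equation}
In particular $\ell(I)$ is bounded on all of $\cK$: the factor $\sqrt n$ has disappeared. By \eqref{eq:rel} applied to step functions, there is a bounded operator $L:\cK\to L^2(\R;\cK)$ such that
\begin{equation}\label{eq:L}
L^*(1_If)=\ell(I)^*f,\qquad\int_I(L\varphi)(t)\,dt=\ell(I)\varphi,\qquad(LbL^*g)(t)=(\eta_tb)\,g(t).
\end{equation}

For $v\in H^1((s,T);\cK)$ we need a meaning for $t\mapsto(Lv(t))(t)$. We define it by the Bochner integral
\[
\gamma v=Lv(s)+\int_s^T1_{(\tau,T)}\,Lv'(\tau)\,d\tau\ \in L^2((s,T);\cK).
\]
On any subinterval $I=[t_0,t_1]$,
\begin{equation}\label{eq:gamma}
\|\gamma v-Lv(t_0)\|_{L^2(I)}\leq\|L\|\,\|v'\|_{L^1(I)}.
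\end{equation}
So, for partitions into intervals $I_k=[t_k,t_{k+1})$ of length at most $\delta$,
\begin{equation}\label{eq:riemann}
\Big\|\gamma v-\sum_k1_{I_k}Lv(t_k)\Big\|_{L^2}\leq\|L\|\,\delta^{1/2}\|v'\|_{L^2}.
\end{equation}

\subsection{The limit equation}

We consider, for $u\in C([s,\infty);\cK)$ and $v\in H^1_{\rm loc}([s,\infty);\cK)$, the system
\begin{equation}\label{eq:limit}
u(t)=v(t)-iL^*(1_{[s,t]}u),\qquad v'=-i\gamma v-\Theta u,\qquad v(s)=\psi .
\end{equation}

\begin{lemma}\label{le:ito}
Let $(u,v)$ solve \eqref{eq:limit} and let $b\in C_0(X)\oplus\mathbb C1$ be real. Then $\langle u,bu\rangle$ is absolutely continuous and
\begin{equation}\label{eq:ito}
\frac d{dt}\langle u,bu\rangle=\langle u,(\eta_tb-\sigma b)u\rangle+2\Im\langle u,\ b\,\gamma v-\gamma(bv)\rangle .
\end{equation}
In particular $\|u(t)\|=\|\psi\|$, and \eqref{eq:limit} has at most one solution.
\end{lemma}

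\begin{proof}
Put $g(t)=-iL^*(1_{[s,t]}u)$, so that $u=v+g$. By \eqref{eq:L},
\[
\langle g(t),bg(t)\rangle=\int_s^t\langle u,(\eta_\tau b)u\rangle\,d\tau .
\]
On $(s,t)$ we have $Lbv(t)=\gamma(bv)+\int_s^t1_{(s,\tau)}Lbv'(\tau)\,d\tau$. Hence
\[
\langle g(t),bv(t)\rangle=i\int_s^t\langle u,\gamma(bv)\rangle\,d\tau+\int_s^t\langle g,bv'\rangle\,d\tau .
\]
Adding $\langle v,bv\rangle$, we obtain
\[
\frac d{dt}\langle u,bu\rangle=\langle u,(\eta_tb)u\rangle+2\Re\langle u,\ bv'+i\gamma(bv)\rangle .
\]
Insert the equation for $v'$ and use $2\Re\Theta=\sigma$. For $b=1$ the right-hand side of \eqref{eq:ito} vanishes.
\end{proof}

\begin{theorem}\label{th:limit}
For every $\psi\in\cK$ the system \eqref{eq:limit} has a unique solution $u(t)=\sU(t,s)\psi$, and $\sU(t,s)$ is an isometry. For every family $(\psi_h)$ and all $t\geq s$,
\[
\big[U_h^0(-t)\,U_h(t-s)\,U^0_h(s)\psi_h\big]=\sU(t,s)[\psi_h].
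\]
\end{theorem}

\begin{proof}
It suffices to show that the left-hand side solves \eqref{eq:limit}. We take $s=0$; the proof is the same for other $s$. If $V\notin L^2$, we replace it by $V_h\in\cD$, chosen so close to $V$ that $V_h\to V$ in $L^{r'}$ and that $U_h(t)\psi_h$ changes by at most $h$ for $|t|\leq1/h$. This changes none of the classes.

Let $u_{h,n}$ and $j_{h,n}$ be as in Section~\ref{sec:stri}, and let $v_{h,n}(t)=\Pi_n\psi_h-i\int_0^tj_{h,n}$. Then \eqref{eq:duh} gives
\begin{align*}
u_{h,n}(t)&=v_{h,n}(t)-i\int_0^ta_h^*(\tau)u_{h,n-1}(\tau)\,d\tau,\\
v_{h,n}(t)&=\Pi_n\psi_h-i\int_0^ta_h(\tau)v_{h,n+1}(\tau)\,d\tau-\int_0^t(S_hu_{h,n})(\tau)\,d\tau .
\end{align*}
Let $u_n(t),v_n(t)\in\cK_n$ be the classes of $u_{h,n}(t),v_{h,n}(t)$, and let $\psi_n=[\Pi_n\psi_h]$. By Lemma~\ref{le:apriori}, $u_n$ is continuous, and
$\sum_k|I_k|^{-1}\|v_n(t_{k+1})-v_n(t_k)\|^2\leq C^24^n$ for every partition of $[0,T]$. Hence $v_n\in H^1((0,T);\cK_n)$ and
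\begin{equation}\label{eq:2n}
\|v_n'\|_{L^2(0,T)}\leq C2^n .
\end{equation}

Take a partition of $[0,t]$ of mesh $\delta$. In the three integrals above, replace $u_h$ and $v_h$ on $I_k$ by their values at $t_k$. The errors are $O_n(\delta^{1/2})$, uniformly in $h$. For $u_h$ this follows from Lemmas~\ref{le:stri} and~\ref{le:apriori}. For $v_h$ it follows from the proof of \eqref{eq:riemann}, with $L$ replaced by $\varphi\mapsto a_h(\cdot)\varphi$. The last integral becomes
\[
\sum_{l<k}A_h(I_k)A_h(I_l)^*u_{h,n}(t_l)+\sum_k\iint_{s<\tau,\ s,\tau\in I_k}a_h(\tau)a_h^*(s)\,ds\,d\tau\ u_{h,n}(t_k).
\]
By Proposition~\ref{pr:comm} its class is $\sum_k|I_k|\Theta u_n(t_k)$. We pass to the classes and then let $\delta\to0$, using \eqref{eq:L} and \eqref{eq:riemann}. This gives
\[
u_n(t)=v_n(t)-iL^*(1_{[0,t]}u_{n-1}),\qquad v_n'=-i\gamma v_{n+1}-\Theta u_n,\qquad v_n(0)=\psi_n .
\]

It remains to sum over $n$. Since $\sum_n\|u_n(t)\|^2\leq\sup_h\|\psi_h\|^2$, both $u(t)$ and $v(t)$ belong to $\cK$. Let $I=[t_0,t_1]$ satisfy $\|L\|\,|I|^{1/2}\leq1/4$, and put $y_n=\|v_n'\|_{L^2(I)}$. By \eqref{eq:gamma},
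\[
y_n\leq\alpha_n+\tfrac14y_{n+1},\qquad\alpha_n=\|L\|\|v_{n+1}(t_0)\|+\|\Theta\|_\infty\|u_n\|_{L^2(I)},
\]
and $(\alpha_n)$ is square summable. Thanks to \eqref{eq:2n} we can iterate and obtain $y_n\leq\sum_{m\geq0}4^{-m}\alpha_{n+m}$. So $(y_n)$ is square summable and $v\in H^1_{\rm loc}$. The first equation of \eqref{eq:limit} then shows that $u$ is continuous.
\end{proof}

\begin{corollary}\label{co:tight}
If $(\psi_h)$ is tight, so is $(U_h(t)\psi_h)$ for every $t\in\R$. If moreover $t_h\geq0$ and $t_h\to t$, then $u_h(t)=U_h^0(-t)U_h(t)\psi_h$ satisfies $\|u_h(t_h)-u_h(t)\|\to0$.
\end{corollary}

\begin{proof}
For $t\geq0$ and every $\fU$ we have $\|[u_h(t)]\|=\|[\psi_h]\|=\lim_\fU\|u_h(t)\|$, which is tightness. Complex conjugation gives the case $t<0$. By Lemma~\ref{le:apriori}, $[u_h(t_h)]=[u_h(t)]$. So $(u_h(t_h))$ is tight as well, and the difference tends to $0$.
\end{proof}

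\subsection{The Boltzmann equation and its source term}

For a tight family with class $\psi$ and $u(t)=\sU(t,0)\psi$, the Wigner measures along $\fU$ are
\begin{equation}\label{eq:mu}
\mu_t(b)=\langle u(t),(b\circ\Phi_t)\,u(t)\rangle .
\end{equation}
Note that $(\eta_\tau-\sigma)(c\circ\Phi_\tau)=(Qc)\circ\Phi_\tau$. So \eqref{eq:ito} without its last term, integrated in time and applied to $b\circ\Phi_t$, reads
\[
\mu_t(b)=\mu_0(b\circ\Phi_t)+\int_0^t\mu_\tau\big(Q(b\circ\Phi_{t-\tau})\big)\,d\tau .
\]
This is Duhamel's formula for the Boltzmann equation, whose only bounded solution is $B_t^*\mu_0$. Thus $\mu_t=B_t^*\mu_0$ for all $t\geq0$ if and only if
\begin{equation}\label{eq:source}
\Im\langle u,\ b\,\gamma v-\gamma(bv)\rangle=0\quad\text{a.e., for every real }b\in C_0(X).
\end{equation}
The same equivalence holds from any other initial time.

\section{Outgoing data}\label{sec:out}

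\subsection{Incoming projections}

Let $\cK^c$ be the closed span of $C_0(X)\cK$ and let $E$ be the projection on it. Let $\chi_m\in C_c(X;[0,1])$ be equal to $1$ on the ball of radius $m$. Then $\chi_m\to E$ strongly. For real $b\in C_c(X)$, \eqref{eq:rel} gives
\begin{align*}
\|(1-\chi_m)\ell(I)b\|^2&\leq\Big\|(1-\chi_m)^2\int_I\eta_t(b^2)\,dt\Big\|_\infty,\\
\|(1-\chi_m)\ell(I)^*b\|^2&\leq\Big\|b^2\int_I\eta_t\big((1-\chi_m)^2\big)dt\Big\|_\infty .
\end{align*}
Both right-hand sides vanish for large $m$, because collisions preserve $|p|$. So $E$ commutes with $\ell(I)$, as well as with $BUC(X)$ and $\Pi_n$. By uniqueness in \eqref{eq:limit}, it commutes with $\sU(t,s)$. Both \eqref{eq:out} and \eqref{eq:mu} involve only $E\psi$. \emph{From now on we replace $\psi$ by $E\psi$ and work in $\cK^c$.}

For an interval $I$, let $P(I)$ be the projection on the closed span of the vectors $b\,\ell(J)^*f$, where $b\in C_0(X)$, $J\subset I$ is a bounded interval and $f\in\cK^c$. It commutes with $BUC(X)$ and with $\Pi_n$. By \eqref{eq:rel}, $P(I)P(I')=0$ when $|I\cap I'|=0$. Since $\chi_m\to1$ strongly on $\cK^c$, we have $L^*(1_Ig)\in\Ran P(I)$, and therefore
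\begin{equation}\label{eq:LP}
LP(I)=1_IL .
\end{equation}
Put $P_t=P((t,\infty))$. A tight family is outgoing if and only if $P_0\psi=0$ for every $\fU$. Conjugating by $U_h^0(t)$, we see that its evolution at time $t$ is outgoing if and only if $P_tu(t)=0$ for every $\fU$.

We record two facts. Solutions of \eqref{eq:limit} satisfy $P_tu(t)=P_tv(t)$. Moreover \eqref{eq:riemann} and \eqref{eq:LP} show that, for every $\cK^c$-valued $H^1$ function $w$,
\begin{equation}\label{eq:nogamma}
P_tw(t)=0\ \text{ for all }t\quad\Longrightarrow\quad\gamma(bw)=0\ \text{ for all }b\in BUC(X).
\end{equation}

\begin{lemma}\label{le:stab}
Let $(u,v)$ solve \eqref{eq:limit}, let $m\geq0$ and put $\Pi=\Pi_{\geq m}$. If $P_s\Pi\psi=0$, then $P_t\Pi u(t)=0$ for all $t\geq s$.
\end{lemma}

\begin{proof}
Let $G(t)=\int_s^t\|P_\tau\Pi v'(\tau)\|\,d\tau$. Since $P_t=P_tP_\tau$ for $\tau\leq t$,
\[
\|P_t\Pi u(t)\|=\|P_t\Pi v(t)\|\leq G(t).
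\]
The definition of $\gamma$ and \eqref{eq:LP} give $\|\gamma(\Pi v)\|_{L^2(s,t)}\leq\|L\|G(t)$. As $\gamma$ lowers the level by one, $\Pi v'=-i\Pi\gamma(\Pi v)-\Theta\Pi u$. Hence, if $G(t_0)=0$ and $t\geq t_0$,
\[
G(t)\leq\big(\|L\|\,|t-t_0|^{1/2}+\|\Theta\|_\infty|t-t_0|\big)\,G(t).
\]
Starting from $t_0=s$ and proceeding in steps of fixed length, we get $G\equiv0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:stable}}

Stability under $b^h$ and $\Pi_n$ follows from the definition and \eqref{eq:calc}. Stability under $U_h(t)$ follows from Corollary~\ref{co:tight} and Lemma~\ref{le:stab} with $m=0$. This proves a). By \eqref{eq:nogamma} we also have $\gamma v=\gamma(bv)=0$, so \eqref{eq:source} holds for every $\fU$. Hence \emph{outgoing families obey the averaged Boltzmann law.}

We turn to b). By Corollary~\ref{co:tight}, \eqref{eq:calc} and the continuity of $t\mapsto(b\circ\Phi_t,B_tb)$, it suffices to treat a fixed $t$. By tightness and a), we may assume that $\psi_h$ has bounded degree, that is $\psi_h=\Pi_{\leq M_0}\psi_h$. We use hypercontractivity \cite[Chapter~5]{Jan}: on Hilbert space valued chaoses of bounded degree, all $L^q(\Omega)$ norms with $2\leq q<\infty$ are equivalent.

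\medskip\noindent\textbf{Step 1.} \emph{If $(F_h)$ is bounded in $L^2(\Omega)$ and has bounded degree, then $(F_h\psi_h)$ is outgoing.}

This family is bounded in $\cH$ and has bounded degree. Let $I=[0,T]$, $c\in C_0(X)$ and $\varphi_h=c^h\psi_h$. By \eqref{eq:out} and hypercontractivity, $F_hA_h(I)\varphi_h\to0$. So it suffices to show that
\[
Z_h=A_h(I)(F_h\varphi_h)-F_hA_h(I)\varphi_h
\]
tends to $0$. Now $Z_h$ is linear in $V$ and is $O(\|V\|_{L^{r'}})$ uniformly in $h$, so we may take $V\in\cD$. Since $\mathsf D$ is a derivation,
\[
Z_h=\sqrt h\int_0^{T/h}e^{-is\Delta}w_he^{is\Delta}\varphi_h\,ds,\qquad w_h(x)=\int V(y-x)\mathsf D_yF_h\,dy .
\]
As $2d/3\geq2$, Young's inequality gives $\|w_h\|_{L^{2d/3}}\leq C\|\mathsf DF_h\|_{L^2(\R^d)}$. For each realization we test $Z_h$ against a function of $L^2(\R^d)$, and use H\"older's inequality and \eqref{eq:KT} with $q=8/3$. This gives
\[
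\|Z_h\|_{L^2(\R^d)}\leq C\sqrt h\,(T/h)^{1/4}\,\|\mathsf DF_h\|_{L^2(\R^d)}\|\varphi_h\|_{L^2(\R^d)} .
\]
By hypercontractivity, $\|Z_h\|_\cH=O(h^{1/4})$.

\medskip\noindent\textbf{Step 2.} \emph{Each chaos component of $Y_h=Y_h(t,b)$ tends to $0$.}

The bound $|Y_h|\leq2\|b\|_\infty\|\psi_h\|^2_{L^2(\R^d)}$ shows that $(Y_h)$ is bounded in $L^2(\Omega)$. Apply the polarized form of the averaged law to the outgoing families $(F_h\psi_h)$ and $(\psi_h)$. Since $U_h(t)$ commutes with $F_h$, we get $\E(\overline{F_h}Y_h)\to0$. The choice $F_h=\Pi_mY_h$ gives $\|\Pi_mY_h\|_{L^2}\to0$. Consequently $\|e^{-\varepsilon N}Y_h\|_{L^2}\to0$ for every $\varepsilon>0$.

\medskip\noindent\textbf{Step 3.} For $M\geq M_0$, define $Y_h^M$ like $Y_h$, with $\psi_h(t)$ replaced by $\Pi_{\leq M}\psi_h(t)$. It has degree at most $2M$, and $\|Y_h^M\|_{L^2}\leq C_M$. Since $(\psi_h(t))$ is tight, $\limsup_h\|Y_h-Y_h^M\|_{L^1}\to0$ as $M\to\infty$. The operator $e^{-\varepsilon N}$ is a contraction of $L^1(\Omega)$, so
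\[
\|Y_h\|_{L^1}\leq\|e^{-\varepsilon N}Y_h\|_{L^2}+2\|Y_h-Y_h^M\|_{L^1}+2M\varepsilon C_M .
\]
Let $h\to0$, then $\varepsilon\to0$, then $M\to\infty$.\qed

\subsection{Proof of Proposition~\ref{pr:geom}}

By Lemma~\ref{le:stri} and density, it suffices to prove $A_h(I)b^h\Pi_n\psi_h\to0$ for $V\in C_c^\infty$, $b\in C_c^\infty(X)$ and $I=[\delta,T]$ with $\delta>0$. By \eqref{eq:comm1} and \eqref{eq:diffuse}, the part of $b$ near $p=0$ gives an arbitrarily small contribution. So we may assume $\varepsilon\leq|p|\leq1/\varepsilon$ on the support of $b$.

Pass to a subsequence along which $(\Pi_n\psi_h)$ has a relative Wigner measure $\nu$. The compact set
\[
K=\{(-2tp,p):\ t\in I,\ \varepsilon\leq|p|\leq1/\varepsilon\}
\]
has $\nu(K)=0$. Let $\chi\in C_c^\infty(\R^{2d};[0,1])$ be equal to $1$ near $K$. The first bound of Lemma~\ref{le:stri} does not use the symmetry of $\varphi$. Hence
\[
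\limsup_h\|A_h(I)b^h\chi^{\rm rel}\Pi_n\psi_h\|^2\leq C\int\chi^2\,d\nu,
\]
which can be made arbitrarily small.

Up to $O(h)$, the operator $b^h(1-\chi^{\rm rel})$ is the Weyl quantization of $c(x,p)=b(x,p)(1-\chi(x-hy,p))$. By the exact Egorov theorem, $U_h^0(t)c^{\rm Weyl}=(c\circ\Phi_{-t})^{\rm Weyl}U_h^0(t)$. For $t\in I$, the symbol $c\circ\Phi_{-t}$ vanishes when $|x-hy|$ is smaller than a fixed constant. Since $V$ has compact support, $a_h(t)c^{\rm Weyl}=O(h^\infty)$ uniformly for $t\in I$. Thus $A_h(I)b^h(1-\chi^{\rm rel})\to0$.\qed

\section{Arbitrary tight data}\label{sec:all}

\subsection{Proof of Theorem~\ref{th:max}}

Suppose that some element of $\mathcal C$ is not outgoing. Then, for some $\fU$, there is a least $n$ such that $P_0\Pi_nE[\psi_h]\neq0$ for some $(\psi_h)\in\mathcal C$. Necessarily $n\geq1$. Put $\psi=\Pi_nE[\psi_h]$. For $c\in C_c(X)$, let $(u,v)$ solve \eqref{eq:limit} from time $0$ with datum $c\psi$. This datum is the class of an element of $\mathcal C$, so \eqref{eq:source} holds.

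\medskip\noindent\textbf{Step 1: computation of the source.} We have $P_tu_m(t)=0$ for all $m\neq n$. For $m<n$ this follows from the dynamical stability of $\mathcal C$ and the minimality of $n$. For $m>n$ it follows from Lemma~\ref{le:stab}. By \eqref{eq:nogamma}, $\gamma(bv_m)=0$ for all $m\neq n$ and all $b\in BUC(X)$.

In particular $v_n'=-\Theta u_n$, and so
\[
v_n(t)-e^{-t\Theta}c\psi=-\int_0^te^{-(t-s)\Theta}\Theta\,(u_n-v_n)(s)\,ds\ \in\Ran P([0,t]).
\]
Using \eqref{eq:nogamma} again, we get
\[
\gamma(bv)=\gamma(be^{-t\Theta}c\psi),\qquad f:=\gamma v=\gamma(e^{-t\Theta}c\psi),
\]
and these functions take their values at level $n-1$. For $m\leq n-2$ we have $v_m'=-\Theta u_m$ and $v_m(0)=0$. By induction on $m$, these levels vanish. Therefore $w=u_{n-1}=v_{n-1}$ satisfies
\[
w'=-if-\Theta w,\qquad w(0)=0 .
\]

\medskip\noindent\textbf{Step 2: positivity.} Let $b\in C_0(X)$ satisfy $b\geq0$ and $bc=0$. Then $\gamma(bv)=0$, and \eqref{eq:source} becomes
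\[
0=2\Im\langle w,bf\rangle=2\Re\langle w,b(w'+\Theta w)\rangle=\frac d{dt}\langle w,bw\rangle+\langle w,\sigma bw\rangle .
\]
Hence $bw=0$, and then $bf=0$. We have shown that $b\,\gamma(e^{-t\Theta}c\psi)=0$ whenever $b\geq0$ and $bc=0$.

Apply this with $c$ replaced by $e^{t_0\Theta}c$, and integrate over $J=[t_0,t_0+\delta]$. By \eqref{eq:gamma}, $\|b\,\ell(J)c\psi\|=O(\delta^{3/2})$ uniformly in $t_0\geq0$. Summing over a partition and letting $\delta\to0$, we obtain, for every bounded interval $I\subset[0,\infty)$,
\begin{equation}\label{eq:local}
b\,\ell(I)\,c\psi=0\qquad\text{whenever }b\geq0\text{ and }bc=0 .
\end{equation}

\medskip\noindent\textbf{Step 3: collisions change the momentum.} Choose continuous functions $\phi_j,\tilde\phi_j:\R^d_p\to[0,1]$ such that $\sum\phi_j^2=1$ and $\tilde\phi_j\phi_j=\phi_j$. We require their supports to have diameter at most $\varepsilon$, and overlap bounded in terms of $d$. By \eqref{eq:local} with $b=\chi_m(1-\tilde\phi_j)$ and $m\to\infty$,
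\[
\ell(I)\phi_j^2c\psi=\tilde\phi_j\,\ell(I)\phi_j^2c\psi .
\]
Only finitely many of these vectors are non-zero. The bounded overlap and \eqref{eq:rel} give
\[
\|\ell(I)c\psi\|^2\leq C_d\sum_j\|\ell(I)\phi_j^2c\psi\|^2\leq C_d\,|I|\,\sup_{p,j}\sigma(p,\operatorname{supp}\phi_j)\ \|c\psi\|^2 .
\]
By \eqref{eq:diffuse} the right-hand side tends to $0$ with $\varepsilon$. So $\ell(I)c\psi=0$ for all $c\in C_c(X)$ and all bounded $I\subset[0,\infty)$. This means $P_0\psi=0$, a contradiction.\qed

\subsection{Proof of Theorem~\ref{th:attract}}

Tightness is Corollary~\ref{co:tight}. Extract a subsequence along which $\mu_t(b)$ exists for all rational $t\geq0$ and all $b\in C_0(X)$. For each $\fU$ on this subsequence, the measures \eqref{eq:mu} are weakly continuous in $t$. So they do not depend on $\fU$, and the limits exist for all $t\geq0$.

Now fix any subsequence along which these limits exist, and an ultrafilter $\fU$ on it. Let $g(t)=\|P_tu(t)\|$. This is the distance from $u(t)$ to the space $\Ker P_t$ of vectors which are outgoing at time $t$. Theorem~\ref{th:limit} gives $u(t+s)=\sU(t+s,t)u(t)$. By Lemma~\ref{le:stab}, $g$ is non-increasing. By the same lemma and \eqref{eq:nogamma}, the evolution of $(1-P_t)u(t)$ from time $t$ satisfies \eqref{eq:source}, and hence the Boltzmann equation. It stays at distance $g(t)$ from $u$, because $\sU$ is isometric. Therefore
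\[
\sup_{s\geq0}\|\mu_{t+s}-B_s^*\mu_t\|_{TV}\leq4\|\psi\|\,g(t).
\]

It remains to prove that $g(t)\to0$. Let $\mathcal N_T$ be the closed span of the vectors
\[
b_1\ell(I_1)^*\,b_2\ell(I_2)^*\cdots b_k\ell(I_k)^*\varphi,\qquad k\geq0,\quad b_j\in C_0(X),\quad I_j\subset[0,T],\quad\varphi\in\Ker P_0 .
\]
Then $\mathcal N_T\subset\Ker P_T$. This space is invariant under $BUC(X)$ and under $\ell(I)^*$ for $I\subset[0,T]$. It is also invariant under $\ell(I)$ for $I\subset[0,T]$, by \eqref{eq:rel} and because $\ell(I)$ vanishes on $\Ker P_0$. By uniqueness in \eqref{eq:limit}, the projection on $\mathcal N_T$ commutes with $\sU(T,0)$. Hence
\[
g(T)\leq\operatorname{dist}(u(T),\mathcal N_T)=\operatorname{dist}(\psi,\mathcal N_T).
\]
Finally, the level $n$ of $\cK^c$ is spanned by the level $n$ of $\Ker P_0$ and by the vectors $b\,\ell(I)^*f$, with $I\subset[0,\infty)$ bounded and $f$ of level $n-1$. By induction on $n$, the increasing union $\bigcup_T\mathcal N_T$ is dense in $\cK^c$. Thus $g(T)\to0$.\qed

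\end{document}
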